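\documentclass[10pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm,mathrsfs,dsfont,enumitem}
\usepackage[colorlinks]{hyperref}
\setlist[enumerate,1]{label=\textnormal{(\alph*)}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\fA}{\mathfrak{A}}
\newcommand{\tA}{\tilde{\mathfrak{A}}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbP}{\mathbb{P}}
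\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\1}{\mathds{1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ev}[1]{\langle #1\rangle}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[The Topological Type of the Space of Pure States]{On the Homeomorphism and Homotopy Type of the Space of Pure States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the pure state space $\sP(\fA)$ of every nonelementary, simple, separable $C^*$-algebra $\fA$ is homeomorphic to $\ell^2$ in the weak* topology. Spiegel and Pflaum had proved weak contractibility under the additional hypothesis of real rank zero. Separability cannot be dropped. For a general separable $\fA$, the kernel map $\sP(\fA)\to\Prim(\fA)$ is both a Serre fibration and a weak homotopy equivalence exactly when no irreducible representation of dimension greater than one has a nonzero compact operator in its range. For $\cZ$-stable $\fA$, the space $\Prim(\fA)$ even determines the homotopy type of $\sP(\fA)$. Finally, a twisted field of CAR algebras shows that in general the word ``weak'' cannot be removed, even when $\Prim(\fA)$ is compact and metrizable. The same algebra answers the Global Glimm Problem in the negative.
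\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our starting point is a theorem of Spiegel and Pflaum \cite{SP}: if $\fA$ is a nonelementary, simple, separable $C^*$-algebra of real rank zero, then its pure state space $\sP(\fA)$ is weakly contractible in the weak* topology. Before their work, path-connectedness was known from results of Eilers \cite{Eilers}, and simple connectedness was known for UHF algebras \cite[Thm.~4.21]{BHM}.

Our main result, Corollary \ref{cor:main}, is that $\sP(\fA)$ is \textit{homeomorphic to the Hilbert space $\ell^2$} for \textit{every} nonelementary, simple, separable $\fA$. In particular, $\sP(\fA)$ is contractible, whatever the real rank of $\fA$. More precisely, the pure states lie in the state space of $\fA$ (or of its unitization) as the pseudo-interior $(-1,1)^\bbN$ lies in the Hilbert cube $[-1,1]^\bbN$. Theorem \ref{thm:pair} shows that a separable $C^*$-algebra has this last property if and only if it is prime and antiliminal.

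The idea is already visible in the construction of a single path. Fix an irreducible representation of $\fA$ and two states $\varphi_0,\varphi_1$. By a lemma of Glimm, each $\varphi_i$ is the limit of the vector states of a weakly null sequence. We can therefore find orthonormal vectors $\Psi_0,\Psi_1$ which approximately represent $\varphi_0,\varphi_1$, and whose mixed matrix elements are small on a given finite subset of $\fA$. On that subset the superposition $\sqrt{1-t}\,\Psi_0+\sqrt{t}\,\Psi_1$, which defines a pure state, is close to the mixture $(1-t)\varphi_0+t\varphi_1$. Replacing $(1-t,t)$ by a partition of unity, we can approximate any continuous family of states by a continuous family of pure states, regardless of the dimension of the parameter space. Applied to the straight-line contraction of the state space, this contracts $\sP(\fA)$. A criterion from infinite-dimensional topology then yields the homeomorphism.

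If $\fA$ is not simple, the natural space to compare $\sP(\fA)$ with is the primitive ideal space. Let $\kappa:\sP(\fA)\to\Prim(\fA)$ send a pure state to the kernel of its GNS representation. For every separable $\fA$, we show that $\kappa$ is bijective on $\pi_0$ and $\pi_1$ and surjective on $\pi_2$. It is both a Serre fibration and a weak homotopy equivalence if and only if no irreducible representation of dimension greater than one has a nonzero compact operator in its range (Corollary \ref{cor:weak_equivalence}). Thus
\[
\pi_n(\sP(\fA),\omega)\cong\pi_n(\Prim(\fA),\kappa(\omega))\qquad\text{for all $n$ and $\omega$}
\]
for all such algebras, with no separation assumption on $\Prim(\fA)$.

One would like to remove the word ``weak'' here too. We prove that separable $\cZ$-stable $C^*$-algebras with homeomorphic primitive ideal spaces have homotopy equivalent pure state spaces (Corollary \ref{cor:Z_stable}). In general this is false. Theorem \ref{thm:twisted} gives a continuous field of CAR algebras over a compact metrizable space whose pure state space is not homotopy equivalent to that of the trivial field. This algebra has no full square-zero element, so it is also a counterexample to the Global Glimm Problem (Corollary \ref{cor:glimm}). Separability is needed as well: a type II$_1$ factor is simple and has real rank zero, but its pure state space has $\pi_2\cong\bbZ$ (Proposition \ref{prop:nonseparable}).

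Section \ref{sec:tools} collects the topological tools. In Section \ref{sec:vector} we construct families of vector states and prove the main result. In Section \ref{sec:kernel} we apply Michael's finite-dimensional selection theorem to $\kappa$, and in Section \ref{sec:Z} we remove the restriction on the dimension for $\cZ$-stable algebras. The two counterexamples are in Section \ref{sec:comparison}.

Several of our ideas have precedents. Lindenstrauss, Olsen, and Sternfeld \cite{LOS} showed that the extreme points of the Poulsen simplex form a copy of $\ell^2$, and Theorem \ref{thm:pair} is the analogue for state spaces. The characterization of the algebras whose pure states are dense goes back to Glimm \cite{Glimm} and to Tomiyama and Takesaki \cite{TT}. The use of the finite-dimensional selection theorem for this problem comes from \cite{SP}, where it is applied in the unitary group. The homotopies in \cite{SP} are implemented by continuous families of unitaries, which we do not claim for ours. Continuous fields of mixed states have been obtained from the convex-valued selection theorem before, for example in \cite{HK}. Characteristic classes on infinite products were used by Hirshberg, R{\o}rdam, and Winter \cite{HRW} to construct fields of CAR algebras that are not $\cZ$-stable. The particular obstruction we use is a Borsuk--Ulam theorem for products of spheres, known from mass partition problems \cite{Ramos,Guth}.

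\subsection*{Notation and Conventions}

All $C^*$-algebras and irreducible representations are nonzero. Inner products are conjugate-linear in the first variable. We write $\bbS\cH$ and $\bbP\cH$ for the unit sphere and the projective space of a Hilbert space $\cH$, and $I=[0,1]$. For vectors $\Psi,\Omega$ in a representation $\pi$, we put $\omega_{\Psi,\Omega}=\ev{\Psi,\pi(\,\cdot\,)\Omega}$ and $\omega_\Psi=\omega_{\Psi,\Psi}$. We call an irreducible representation \textit{essential} if its range contains no nonzero compact operator.

Let $\tA$ be $\fA$ if $\fA$ is unital and the unitization of $\fA$ otherwise. We regard $\sP(\fA)$ as a subspace of the state space $\sS(\tA)$, always with the weak* topology. If $\fA$ is separable, we fix a dense sequence $(B_k)_{k\ge1}$ in its unit ball and define, for bounded functionals on $\tA$,
\[
\norm{\varphi}_w=\sum_{k\ge1}2^{-k}|\varphi(B_k)|\qquad\text{and}\qquad d(\varphi,\psi)=\norm{\varphi-\psi}_w .
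\]
Then $d$ metrizes $\sS(\tA)$ with diameter at most $2$, and $\varphi\mapsto(2^{-k}\varphi(B_k))_k$ embeds $\sS(\tA)$ affinely in $\ell^1$ and in $\ell^2$.

We use the following standard facts \cite[\S4.3]{Pedersen}. The map $\kappa$ is continuous, open, and surjective. If $\fA$ is separable, then $\sP(\fA)$ is Polish, $\Prim(\fA)$ is a second countable $T_0$ space, and $\fA$ is primitive if it is prime. We write $\sP_J=\kappa^{-1}(J)$ for $J\in\Prim(\fA)$.

\section{Selections and Pseudo-Interiors}\label{sec:tools}

A \textit{carrier} $\phi$ from $X$ to $Y$ assigns a nonempty set $\phi(x)\subset Y$ to each $x\in X$. It is \textit{lower semicontinuous} if $\{x:\phi(x)\cap O\ne\varnothing\}$ is open for each open $O\subset Y$. A \textit{selection} is a continuous map $g:X\to Y$ with $g(x)\in\phi(x)$ for all $x$. We need Michael's theorems only for metrizable $X$.

\begin{thm}[{\cite[Thm.~3.2$''$, Props.~1.4, 2.3, 2.6, and Lem.~5.2]{MichaelI}}]\label{thm:convex}
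Let $\phi_0$ be a lower semicontinuous carrier from a metrizable space $X$ to a separable Banach space, and let $\phi(x)$ be the closed convex hull of $\phi_0(x)$. Every selection for the restriction of $\phi$ to a closed subset extends to a selection for $\phi$. Moreover, there are selections $g_1,g_2,\ldots$ such that $\{g_n(x):n\in\bbN\}$ is dense in $\phi(x)$ for every $x$.
\end{thm}

A family $\cS$ of subsets of $Y$ is \textit{equi-$LC^n$} if every neighborhood $O$ of a point $y\in\bigcup\cS$ contains a neighborhood $O'$ of $y$ such that, for all $S\in\cS$ and $m\le n$, every continuous map $\bbS^m\to S\cap O'$ is nulhomotopic in $S\cap O$.

\begin{thm}[{\cite[Thm.~1.2]{MichaelII}}]\label{thm:finite}
Let $X$ be metrizable with covering dimension $\dim X\le n+1$, and let $\phi$ be a lower semicontinuous carrier from $X$ to a complete metric space. Suppose that the values of $\phi$ are closed and $n$-connected and form an equi-$LC^n$ family. Then every selection for the restriction of $\phi$ to a closed subset extends to a selection for $\phi$.
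\end{thm}

Let $Q=[-1,1]^\bbN$ and $s=(-1,1)^\bbN$. Keller \cite{Keller} proved that every infinite-dimensional compact convex subset of $\ell^2$ is homeomorphic to $Q$, and Anderson \cite{Anderson} proved that $s$ is homeomorphic to $\ell^2$. A closed subset $C$ of a compact metric space $K$ is a \textit{$Z$-set} if the identity of $K$ is a uniform limit of continuous maps $K\to K\setminus C$. We will recognize the pair $(Q,s)$ by a criterion of Kroonenberg.

\begin{thm}[{\cite[\S1]{Kroonenberg}}]\label{thm:kroonenberg}
Let $K$ be a metric space homeomorphic to $Q$, and let $M\subset K$ be $\sigma$-compact. Suppose that:
\begin{enumerate}
\item the identity of $K$ is a uniform limit of continuous maps $K\to K\setminus M$;
\item $M$ contains copies $M_1\subset M_2\subset\cdots$ of $Q$, with each $M_i$ a $Z$-set in $M_{i+1}$;
\item there are continuous maps $h_i:K\to M_i$ converging uniformly to the identity.
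\end{enumerate}
Then there is a homeomorphism $K\to Q$ that maps $K\setminus M$ onto $s$.
\end{thm}

\section{Continuous Families of Vector States}\label{sec:vector}

Until Theorem \ref{thm:pair}, let $\fA$ be a separable $C^*$-algebra with a faithful essential irreducible representation on $\cH$. We identify $\tA$ with $\fA+\bbC\1\subset\cB(\cH)$. If $T\in\tA$ is compact, then $T\fA$ consists of compact operators in $\fA$, so $T\fA=0$ and $T=0$. Hence the following form of Glimm's lemma applies to $\tA$. Note also that $\omega_\Psi\in\sP(\fA)$ for all $\Psi\in\bbS\cH$.

\begin{lem}[{\cite[Lem.~1.4.11]{BO}}]\label{lem:glimm}
Let $\fB\subset\cB(\cH)$ be a separable $C^*$-algebra containing $\1$ and no nonzero compact operator. For every state $\varphi$ of $\fB$ there is an orthonormal sequence $(\Omega_n)$ in $\cH$ with $\omega_{\Omega_n}\to\varphi$.
\end{lem}

We first prove a version with parameters.

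\begin{thm}\label{thm:superposition}
Let $X$ be separable and metrizable, and let $\varphi:X\to\sS(\tA)$ and $\varepsilon:X\to(0,\infty)$ be continuous. There is a norm-continuous map $\Phi:X\to\bbS\cH$ such that $d(\omega_{\Phi_x},\varphi_x)<\varepsilon(x)$ for all $x\in X$.
\end{thm}

\begin{proof}
Since $X$ is Lindel\"of and paracompact, there are a countable, locally finite partition of unity $(t_i)_{i\ge1}$ and points $x_i\in X$ such that, with $\varepsilon_i=\varepsilon(x_i)/4$,
\begin{equation}\label{eq:cover}
t_i(x)>0\quad\Longrightarrow\quad d(\varphi_x,\varphi_{x_i})<\varepsilon_i\ \text{ and }\ 3\varepsilon_i<\varepsilon(x).
\end{equation}
We recursively choose orthonormal vectors $\Psi_i$ with
\begin{equation}\label{eq:vectors}
d(\omega_{\Psi_i},\varphi_{x_i})<\varepsilon_i\qquad\text{and}\qquad\norm{\omega_{\Psi_i,\Psi_j}}_w<2^{-i-j}\min(\varepsilon_i,\varepsilon_j)\quad(i\ne j).
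\end{equation}
Suppose $\Psi_1,\ldots,\Psi_{i-1}$ have been chosen, and take $(\Omega_n)$ as in Lemma \ref{lem:glimm} for the state $\varphi_{x_i}$. This sequence is weakly null. Projecting $\Omega_n$ onto $\{\Psi_1,\ldots,\Psi_{i-1}\}^\perp$ and normalizing therefore gives, for large $n$, unit vectors $\Omega_n'$ with $\norm{\Omega_n'-\Omega_n}\to0$. Thus $\omega_{\Omega_n'}\to\varphi_{x_i}$, and for $j<i$ the functionals $\omega_{\Omega_n',\Psi_j}$ and $\omega_{\Psi_j,\Omega_n'}$ tend to zero pointwise. They have norm at most one, so they also tend to zero in $\norm{\cdot}_w$. We take $\Psi_i=\Omega_n'$ with $n$ large.

Now set $\Phi_x=\sum_i\sqrt{t_i(x)}\,\Psi_i$. This is a unit vector, and it depends continuously on $x$ by local finiteness. We have
\[
\omega_{\Phi_x}-\varphi_x=\sum_it_i(x)(\omega_{\Psi_i}-\varphi_x)+\sum_{i\ne j}\sqrt{t_i(x)t_j(x)}\;\omega_{\Psi_i,\Psi_j}.
\]
By \eqref{eq:cover} and \eqref{eq:vectors}, the value of $\norm{\cdot}_w$ is less than $2\varepsilon(x)/3$ on the first sum and less than $\varepsilon(x)/3$ on the second.
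\end{proof}

This already gives contractibility. We state it in the local form needed in Section \ref{sec:kernel}.

\begin{cor}\label{cor:contractible}
Let $\sQ\subset\sS(\tA)$ contain $\omega_\Psi$ for every $\Psi\in\bbS\cH$, and let $O$ be a nonempty open convex subset of $\sS(\tA)$. Then $O\cap\sQ$ is contractible.
\end{cor}

\begin{proof}
By Lemma \ref{lem:glimm} there exists $\omega\in O\cap\sQ$. For $(\varphi,t)\in(O\cap\sQ)\times I$, put $L(\varphi,t)=(1-t)\varphi+t\omega\in O$ and
\[
\varepsilon(\varphi,t)=t(1-t)\min\big\{1,\dist\big(L(\varphi,t),\sS(\tA)\setminus O\big)\big\}.
\]
Theorem \ref{thm:superposition} gives a continuous family of vector states $H$ on $(O\cap\sQ)\times(0,1)$ with $d(H,L)<\varepsilon$. Its values lie in $O\cap\sQ$. Since $\varepsilon(\varphi,t)\le t(1-t)$, it extends continuously by $H(\varphi,0)=\varphi$ and $H(\varphi,1)=\omega$.
\end{proof}

We can now identify the pure state space together with its position in the state space.

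\begin{thm}\label{thm:pair}
For a separable $C^*$-algebra $\fA\not\cong\bbC$, the following are equivalent:
\begin{enumerate}
\item $\fA$ is prime and antiliminal;
\item $\fA$ has a faithful essential irreducible representation;
\item there is a homeomorphism $\sS(\tA)\to Q$ that maps $\sP(\fA)$ onto $s$;
\item $\sP(\fA)$ is dense in $\sS(\tA)$.
\end{enumerate}
If these hold, then $\sP(\fA)$ is homeomorphic to $\ell^2$.
\end{thm}

\begin{proof}
(a)$\Leftrightarrow$(b). Either condition provides a faithful irreducible representation. If its range contains a nonzero compact operator, then it contains the liminal ideal of all compact operators. Conversely, a nonzero liminal ideal acts irreducibly, hence by compact operators.

(b)$\Rightarrow$(c). Since $\fA$ is infinite-dimensional, $K=\sS(\tA)$ is homeomorphic to $Q$ by Keller's theorem. The Polish subspace $\sP(\fA)$ is a $G_\delta$ set, so $M=K\setminus\sP(\fA)$ is $\sigma$-compact. Applying Theorem \ref{thm:superposition} to the identity of $K$ gives condition (a) of Theorem \ref{thm:kroonenberg}. In particular, every compact subset of $M$ is a $Z$-set in $K$.

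Fix a non-extreme point $\sigma\in K$, and define $r_\lambda(\varphi)=\lambda\varphi+(1-\lambda)\sigma$ for $0<\lambda<1$. Each $r_\lambda$ embeds $K$ in itself, and $r_\lambda r_\mu=r_{\lambda\mu}$. An extreme point of $K$ in $r_\lambda(K)$ would have to equal $\sigma$, so $r_\lambda(K)\subset M$. Let $\lambda_i=1-2^{-i}$, $h_i=r_{\lambda_i}$, and $M_i=h_i(K)$. Then $h_i$ converges uniformly to the identity. The homeomorphism $h_{i+1}:K\to M_{i+1}$ maps the $Z$-set $r_{\lambda_i/\lambda_{i+1}}(K)$ onto $M_i$, so $M_i$ is a $Z$-set in $M_{i+1}$. Theorem \ref{thm:kroonenberg} now gives (c), and Anderson's theorem gives $\sP(\fA)\cong\ell^2$.

(c)$\Rightarrow$(d) is clear.

(d)$\Rightarrow$(b). Suppose that $A_1,A_2$ are nonzero positive elements of two ideals with zero product. Then $\psi(A_1)\psi(A_2)=0$ holds for all pure states but not for all states, contradicting (d). Hence $\fA$ is prime and has a faithful irreducible representation, necessarily of dimension at least two. Suppose it is not essential. Then $\fA$ contains all compact operators, and in particular the matrix units $E_{ij}$ of two orthonormal vectors $\Psi_1,\Psi_2$. Every pure state is a vector state or vanishes on the compact operators, so it satisfies $|\psi(E_{12})|^2=\psi(E_{11})\psi(E_{22})$. This closed condition fails for $\frac12(\omega_{\Psi_1}+\omega_{\Psi_2})$, again contradicting (d).
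\end{proof}

\begin{cor}\label{cor:main}
If $\fA$ is a nonelementary, simple, separable $C^*$-algebra, then $\sP(\fA)$ is homeomorphic to $\ell^2$. In particular, it is contractible.
\end{cor}

\begin{proof}
Every irreducible representation $\pi$ is faithful. If it were not essential, the compact operators would form a nonzero ideal of the simple algebra $\pi(\fA)$, and $\fA$ would be elementary. So Theorem \ref{thm:pair} applies.
\end{proof}

\section{Lifting Finite-Dimensional Families of Primitive Ideals}\label{sec:kernel}

In this section $\fA$ is any separable $C^*$-algebra. To apply Theorem \ref{thm:finite} to the fibers of $\kappa$, we need neighborhoods that meet every fiber in a set of known homotopy type. Half-spaces have this property, and the next lemma shows that there are enough of them. It is a standard consequence of the ideas behind excision \cite{AAP}.

\begin{lem}\label{lem:peak}
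Given $\omega\in\sP(\fA)$, there is a positive contraction $T\in\fA$ with $\omega(T)=1$ such that the sets $\{\psi\in\sS(\tA):\psi(T)>1-\delta\}$, for $\delta>0$, form a neighborhood basis at $\omega$.
\end{lem}

\begin{proof}
Let $\fN=\{A\in\tA:\omega(A^*A)=0\}$. Purity gives $\ker\omega=\fN+\fN^*$ \cite[Prop.~3.13.6]{Pedersen}. Put $R=\sum_{k\ge1}2^{-k}A_k^*A_k$, where $(A_k)$ is dense in the unit ball of $\fN$. By the Cauchy--Schwarz inequality, a state that vanishes on $R$ vanishes on $\fN+\fN^*$, so it equals $\omega$. The Kadison transitivity theorem gives a positive contraction $E\in\fA$ with $\omega(E)=1$. Let $T=E(\1-R)E$, so that $\omega(T)=1$.

If $\psi(T)=1$, then $\psi(E^2)=1$. Hence $E$ fixes the GNS vector of $\psi$, so $\psi(R)=0$ and $\psi=\omega$. The compact sets $\{\psi:\psi(T)\ge1-\delta\}$ therefore decrease to $\{\omega\}$ as $\delta\to0$, and every neighborhood of $\omega$ contains one of them.
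\end{proof}

\begin{lem}\label{lem:slices}
Let $(\cH,\pi)$ be an irreducible representation of $\fA$ with kernel $J$. Let $T\in\fA$ be self-adjoint, let $c\in\bbR$, and suppose that $O=\{\psi\in\sP_J:\psi(T)>c\}$ is nonempty.
\begin{enumerate}
\item If $\pi$ is essential or one-dimensional, then $O$ is contractible.
\item If $\pi$ is not essential, then $\sP_J\cong\bbP\cH$ and $O$ is $1$-connected.
\end{enumerate}
\end{lem}

\begin{proof}
(a) If $\pi$ is one-dimensional, then $O$ is a point. If $\pi$ is essential, regard $\sP_J$ as a subspace of $\sP(\fA/J)$ and apply Corollary \ref{cor:contractible} to $\fA/J$ with $\sQ=\sP_J$.

(b) Here $\pi(\fA)$ contains all compact operators, and every irreducible representation with kernel $J$ is equivalent to $\pi$ \cite[Cor.~4.1.10]{Dixmier}. Hence taking vector states gives a continuous bijection $\bbP\cH\to\sP_J$. Its inverse is continuous because $\pi(\fA)$ contains the rank one projections. Under this homeomorphism,
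\[
O=\{[\Psi]\in\bbP\cH:\ev{\Psi,(\pi(T)-c)\Psi}>0\}.
\]
Let $P$ be the spectral projection of $\pi(T)$ for $(c,\infty)$. Then $P\Psi\ne0$ for $[\Psi]\in O$, and shrinking $(\1-P)\Psi$ does not decrease $\ev{\Psi,(\pi(T)-c)\Psi}$. Thus $[P\Psi+(1-t)(\1-P)\Psi]$ defines a deformation retraction of $O$ onto $\bbP(P\cH)$. Complex projective spaces of all dimensions are $1$-connected.
\end{proof}

\begin{thm}\label{thm:lifting}
Let $X$ be completely metrizable, let $X_0\subset X$ be closed, and let $f:X\to\Prim(\fA)$ and $\psi:X_0\to\sP(\fA)$ be continuous with $\kappa\circ\psi=f|_{X_0}$. Assume one of the following:
\begin{enumerate}
\item $\dim X\le2$;
\item $\dim X<\infty$, and every irreducible representation of $\fA$ is essential or one-dimensional.
\end{enumerate}
Then $\psi$ extends to a continuous map $\psi:X\to\sP(\fA)$ with $\kappa\circ\psi=f$.
\end{thm}

\begin{proof}
The fibers of $\kappa$ need not be closed, so we work in the pullback
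\[
Y=\{(x,\omega)\in X\times\sP(\fA):f(x)=\kappa(\omega)\}.
\]
Let $(U_k)$ be a countable basis for $\Prim(\fA)$. By the $T_0$ property, $(x,\omega)\in Y$ if and only if, for each $k$, the open conditions $f(x)\in U_k$ and $\kappa(\omega)\in U_k$ either both hold or both fail. For fixed $k$ this describes the union of an open set and a closed set. Hence $Y$ is a $G_\delta$ subset of $X\times\sP(\fA)$, and so it is completely metrizable.

The carrier $\phi(x)=\{x\}\times\sP_{f(x)}$ has closed values in $Y$. For open sets $W\subset X$ and $O\subset\sP(\fA)$, the set of $x$ for which $\phi(x)$ meets $W\times O$ is $W\cap f^{-1}(\kappa(O))$. This is open, so $\phi$ is lower semicontinuous.

Let $n=1$ in case (a), and let $n=\dim X$ in case (b). By Lemma \ref{lem:peak}, the sets $Y\cap(W\times\{\omega:\omega(T)>c\})$, with $W$ open and $T$ self-adjoint, form a basis for $Y$. By Lemma \ref{lem:slices}, each of them meets each $\phi(x)$ in an empty or $n$-connected set. Thus the values of $\phi$ are equi-$LC^n$. Taking $T=0$ and $c=-1$ shows that they are $n$-connected. By Theorem \ref{thm:finite}, the selection $x\mapsto(x,\psi_x)$ extends from $X_0$ to $X$.
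\end{proof}

\begin{cor}\label{cor:weak_equivalence}
Let $\fA$ be a separable $C^*$-algebra. Then $\kappa$ induces a bijection on $\pi_0$ and, at every base point, an isomorphism on $\pi_1$ and a surjection on $\pi_2$. Moreover, the following are equivalent:
\begin{enumerate}
\item every irreducible representation of $\fA$ is essential or one-dimensional;
\item $\kappa$ is a Serre fibration and a weak homotopy equivalence.
\end{enumerate}
\end{cor}

\begin{proof}
The lifting property for $(X,X_0)=(\bbS^n,\text{point})$ gives surjectivity on $\pi_n$, and that for $(I^{n+1},\partial I^{n+1})$ gives injectivity on $\pi_n$. The lifting property for all pairs $(I^n\times I,I^n\times\{0\})$ says that $\kappa$ is a Serre fibration. Thus Theorem \ref{thm:lifting} proves the first assertion and (a)$\Rightarrow$(b).

If (b) holds, then the long exact sequence gives $\pi_2(\sP_J)=0$ for all $J$. Since $\pi_2(\bbP\cH)\cong\bbZ$ whenever $\dim\cH\ge2$, Lemma \ref{lem:slices}(b) yields (a).
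\end{proof}

The algebras all of whose irreducible representations are essential are called \textit{nowhere scattered} \cite{TVnowhere}, and they satisfy (a). The example $\fA=M_2(\bbC)$ shows that the first assertion cannot be improved. For rational rotation algebras that assertion gives $\pi_1(\sP(\fA))\cong\bbZ^2$, as computed in \cite{SP}.

\section{Lifting Infinite-Dimensional Families}\label{sec:Z}

In this section $\fA$ is separable and $\cZ$-stable, meaning that $\fA\cong\fA\otimes\cZ$ for the Jiang--Su algebra $\cZ$. Recall that $\cZ$ is unital, simple, infinite-dimensional, and isomorphic to its infinite tensor power \cite{JS}. We may therefore write
\[
\fA=\fA_0\otimes\cZ_1\otimes\cZ_2\otimes\cdots,\qquad\fA_m=\fA_0\otimes\cZ_1\otimes\cdots\otimes\cZ_m\otimes\1,
\]
where the copies $\cZ_m$ of $\cZ$ lie in the multiplier algebra. We choose the sequence $(B_k)$ defining $d$ inside $\bigcup_m\fA_m$. For $J\in\Prim(\fA)$ we have
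\begin{equation}\label{eq:tags}
A\in\fA_{m-1}\setminus J\ \text{ and }\ W\in\cZ_m\setminus\{0\}\quad\Longrightarrow\quad AW\notin J,
\end{equation}
since $\{W\in\cZ_m:AW\in J\}$ is a proper ideal of $\cZ_m$. All irreducible representations of $\fA$ are essential, because $\cZ$-stability passes to ideals and quotients \cite[\S3]{TW} and elementary algebras are not $\cZ$-stable.

Given $J\in\Prim(\fA)$, let $\sS_J$ be the set of states of $\tA$ that vanish on the ideal $\{A\in\tA:A\fA\subset J\}$. If $\pi$ is irreducible with kernel $J$, then $\sS_J$ is the state space of $\pi(\fA)+\bbC\1$. Hence $\sP_J$ is a dense subset of $\sS_J$ by Lemma \ref{lem:glimm}.

Fix a separable metrizable space $X$ and a continuous map $f:X\to\Prim(\fA)$. By a \textit{field of states} we mean a selection for $x\mapsto\sS_{f(x)}$. The carrier $x\mapsto\sP_{f(x)}$ is lower semicontinuous because $\kappa$ is open, so Theorem \ref{thm:convex} applies. With $(g_n)$ as in that theorem, $\rho=\sum_{n\ge1}2^{-n}g_n$ is a field of states such that
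\begin{equation}\label{eq:faithful}
\rho_x(A)>0\qquad\text{for all positive }A\in\fA\setminus f(x).
\end{equation}

We will make a field of states pure by infinitely many small perturbations. The next lemma provides them.

\begin{lem}\label{lem:faces}
Let $\varphi$ be a field of states and let $\eta:X\to(0,\infty)$ be continuous. There is a field of states $\psi$ such that each $\psi_x$ belongs to a face of $\sS(\tA)$ contained in $\{\chi:d(\chi,\varphi_x)<\eta(x)\}$.
\end{lem}

\begin{proof}
We first work near a point $x_0$. Let $\eta_0=\eta(x_0)/4$, and choose $\omega\in\sP_{f(x_0)}$ with $d(\omega,\varphi_{x_0})<\eta_0$. Take $T$ as in Lemma \ref{lem:peak} and $\delta\in(0,1)$ such that $\chi(T)>1-\delta$ implies $d(\chi,\varphi_{x_0})<\eta_0$. Choose a positive $T'\in\bigcup_m\fA_m$ with $\norm{T-T'}<\delta/4$. Let $h:\bbR\to I$ be continuous, with $h=0$ on $(-\infty,1-\delta/2]$ and $h=1$ on $[1-\delta/4,\infty)$. Put
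\[
E=h(T')\qquad\text{and}\qquad C=\big(T'-(1-\delta/4)\big)_+ .
\]
Then $EC=C$, and $C\notin f(x_0)$ because $\omega(C)>0$. If a state $\chi$ has $\chi(E)=1$, then $\chi(T')\ge1-\delta/2$, and so $d(\chi,\varphi_{x_0})<\eta_0$.

The condition $C\notin f(x)$ is open in $x$. Every open cover of $X$ has a countable open refinement in which each member meets only finitely many others \cite[\S5.3]{Engelking}. We thus obtain such a cover $(O_i)$, numbers $\eta_i>0$, and positive elements $E_i,C_i\in\bigcup_m\fA_m$ with $\norm{E_i}\le1$ and $E_iC_i=C_i$, such that for all $x\in O_i$ and $\chi\in\sS(\tA)$,
\begin{equation}\label{eq:local}
C_i\notin f(x),\qquad3\eta_i<\eta(x),\qquad\chi(E_i)=1\ \Longrightarrow\ d(\chi,\varphi_x)<2\eta_i .
\end{equation}
Choose $N_i\in\bbN$ with $2^{1-N_i}<\eta_i$.

Next we make overlapping pieces orthogonal. Call $i\ne j$ \textit{adjacent} if $O_i\cap O_j\ne\varnothing$. To each unordered adjacent pair assign an integer $m$ so large that $\fA_{m-1}$ contains $E_i,C_i,E_j,C_j$ and all $B_k$ with $k\le\max(N_i,N_j)$. Use different integers for different pairs. By functional calculus, $\cZ_m$ contains positive contractions $V_{ij},V_{ji}$ and nonzero positive elements $W_{ij},W_{ji}$ with
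\[
V_{ij}V_{ji}=0,\qquad V_{ij}W_{ij}=W_{ij},\qquad V_{ji}W_{ji}=W_{ji}.
\]
Put $E_i'=E_i\prod_jV_{ij}$ and $C_i'=C_i\prod_jW_{ij}$, where $j$ runs over the finitely many indices adjacent to $i$. These are products of commuting positive elements, and we have $0\le E_i'\le E_i$ and $E_i'C_i'=C_i'$. Applying \eqref{eq:tags} to the factors $W_{ij}$ in increasing order of $m$ shows that $C_i'\notin f(x)$ for $x\in O_i$. For adjacent $i,j$, the element $V_{ij}$ commutes with $B_k$ for $k\le N_i$ and with every factor of $E_j'$. Therefore
\begin{equation}\label{eq:orthogonal}
E_i'E_j'=0\qquad\text{and}\qquad E_i'B_kE_j'=0\quad(k\le N_i).
\end{equation}

Let $(t_i)$ be a partition of unity with $\supp t_i\subset O_i$. By \eqref{eq:faithful}, the formula
\[
\psi_x(A)=\sum_it_i(x)\frac{\rho_x(C_i'AC_i')}{\rho_x(C_i'C_i')}
\]
defines a field of states. Fix $x$, let $\Lambda=\{i:t_i(x)>0\}$, and put $E'=\sum_{i\in\Lambda}E_i'$. By \eqref{eq:orthogonal} this is a positive contraction, so $F=\{\chi\in\sS(\tA):\chi(E')=1\}$ is a face. It contains $\psi_x$, since $E'C_i'=C_i'$ for $i\in\Lambda$.

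Let $\chi\in F$ have GNS representation $\pi$ and cyclic vector $\Omega$, so that $\pi(E')\Omega=\Omega$. The vectors $\Omega_i=\pi(E_i')\Omega$, for $i\in\Lambda$, are orthogonal with sum $\Omega$, and
\[
\pi(E_i')\Omega_i=\pi(E_i'E')\Omega=\Omega_i .
\]
Hence $\chi'=\sum_{i\in\Lambda}\omega_{\Omega_i}$ is a convex combination of states $\chi_i$ with $\chi_i(E_i)=1$. By \eqref{eq:local}, $d(\chi',\varphi_x)<2\eta(x)/3$. By \eqref{eq:orthogonal}, $\chi(B_k)=\chi'(B_k)$ for $k\le N=\min_{i\in\Lambda}N_i$, so $d(\chi,\chi')\le2^{1-N}<\eta(x)/3$. Thus $d(\chi,\varphi_x)<\eta(x)$.
\end{proof}

\begin{prop}\label{prop:pure_fields}
Let $\varphi$ be a field of states and let $\varepsilon:X\to(0,1]$ be continuous. There is a continuous map $\psi:X\to\sP(\fA)$ with $\kappa\circ\psi=f$ and $d(\psi_x,\varphi_x)\le\varepsilon(x)$ for all $x$.
\end{prop}

\begin{proof}
Let $U_k=\{J:\fI_k\not\subset J\}$ be a countable basis for $\Prim(\fA)$, where the $\fI_k$ are closed ideals. Write $f^{-1}(U_k)$ as a countable union of closed sets $X_{kl}$. Consider the following countably many closed subsets of $X\times\sS(\tA)$:
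\[
X\times\{\tfrac12(\chi+\chi'):d(\chi,\chi')\ge1/n\}\qquad\text{and}\qquad X_{kl}\times\{\chi:\chi|_{\fI_k}=0\}.
\]
Suppose that the graph of a field of states $\psi$ misses all of them. Then $\psi_x$ is a pure state of $\tA$, and it is nonzero on $\fI_k$ whenever $f(x)\in U_k$. Hence $\psi_x\in\sP(\fA)$, and $f(x)\in U_k$ implies $\kappa(\psi_x)\in U_k$. The converse implication holds because $f(x)\subset\kappa(\psi_x)$. So $\kappa(\psi_x)=f(x)$.

Any field of states $\varphi'$ can be moved off any one of these sets by a perturbation smaller than a prescribed positive continuous function. For sets of the first kind, use Lemma \ref{lem:faces} with $\eta\le1/(2n)$. For sets of the second kind, use $(1-\lambda(x))\varphi'_x+\lambda(x)\rho_x$ with $\lambda$ small, positive, and continuous.

Enumerate the sets as $D_1,D_2,\ldots$, and give $X\times\sS(\tA)$ a sum metric. Starting from $\varphi^0=\varphi$ and $\varepsilon_0=\varepsilon$, choose a field of states $\varphi^m$ whose graph misses $D_m$ and which satisfies $d(\varphi^m_x,\varphi^{m-1}_x)<\varepsilon_{m-1}(x)/2$. Then put
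\[
\varepsilon_m(x)=\tfrac12\min\big\{\varepsilon_{m-1}(x),\dist\big((x,\varphi_x^m),D_m\big)\big\}>0 .
\]
The $\varphi^m$ converge uniformly to a field of states $\psi$ with $d(\psi_x,\varphi_x^m)\le\varepsilon_m(x)$ for all $m\ge0$. Its graph therefore misses every $D_m$.
\end{proof}

\begin{thm}\label{thm:soft}
Let $\fA$ be separable and $\cZ$-stable. Let $X$ be any separable metrizable space, let $X_0\subset X$ be closed, and let $f:X\to\Prim(\fA)$ and $\psi:X_0\to\sP(\fA)$ be continuous with $\kappa\circ\psi=f|_{X_0}$. Then $\psi$ extends to a continuous map $\psi:X\to\sP(\fA)$ with $\kappa\circ\psi=f$.
\end{thm}

\begin{proof}
Extend $\psi$ to a field of states $\varphi$ on $X$ by Theorem \ref{thm:convex}. Define $\psi$ on $X\setminus X_0$ by applying Proposition \ref{prop:pure_fields} there, with $\varepsilon(x)=\min\{1,\dist(x,X_0)\}$. The resulting map is continuous at the points of $X_0$ because $\varphi$ is continuous and $d(\psi_x,\varphi_x)\le\dist(x,X_0)$.
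\end{proof}

\begin{cor}\label{cor:Z_stable}
Let $\fA$ and $\fB$ be separable and $\cZ$-stable. Every homeomorphism $\Prim(\fA)\to\Prim(\fB)$ lifts to a homotopy equivalence $\sP(\fA)\to\sP(\fB)$. If $\Prim(\fA)$ is Hausdorff, then $\kappa:\sP(\fA)\to\Prim(\fA)$ is a homotopy equivalence with a continuous section.
\end{cor}

\begin{proof}
Identify the two primitive ideal spaces. Theorem \ref{thm:soft} with $X_0=\varnothing$ gives maps $u:\sP(\fA)\to\sP(\fB)$ and $v:\sP(\fB)\to\sP(\fA)$ that commute with the kernel maps. Applying it with $X=\sP(\fA)\times I$ and $X_0=\sP(\fA)\times\{0,1\}$ gives a homotopy from $v\circ u$ to the identity. The same argument applies to $u\circ v$.

If $\Prim(\fA)$ is Hausdorff, then it is metrizable, being locally compact and second countable. Lifting its identity map gives a section $v$ of $\kappa$, and $v\circ\kappa$ is homotopic to the identity as before.
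\end{proof}

We do not know whether the lift in Corollary \ref{cor:Z_stable} can always be chosen to be a homeomorphism.

\section{Comparison with Twisted CAR Fields and von Neumann Algebras}\label{sec:comparison}

We now show that the dimension restriction in Theorem \ref{thm:lifting}(b) cannot be omitted, and neither can $\cZ$-stability in Corollary \ref{cor:Z_stable}.

The CAR algebra $\fD=M_{2^\infty}$ is the universal $C^*$-algebra generated by anticommuting self-adjoint unitaries $\gamma_1,\gamma_2,\ldots$. The group $G=\{\pm1\}^\bbN$ acts on it by $\alpha_g(\gamma_k)=g_k\gamma_k$. Below, $S$ ranges over the nonempty finite subsets of $\bbN$. Let $\gamma_S$ be the product of the $\gamma_k$ with $k\in S$, multiplied by a phase that makes it self-adjoint. The $\gamma_S$ and $\1$ span a dense subspace of $\fD$. The unique tracial state $\tau$ is faithful and $\alpha$-invariant, so it vanishes on every $\gamma_S$.

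Let $G$ act by coordinatewise sign changes on $\Sigma=\prod_{k\ge1}\bbS^{2^{k-1}}$, and put
\[
\Xi=\Sigma/G=\prod_{k\ge1}\bbR\bbP^{2^{k-1}},
\]
\[
\fT=\{A\in C(\Sigma,\fD):A(gy)=\alpha_g(A(y))\text{ for all }g\in G,\ y\in\Sigma\}.
\]
Then $\fT$ is a unital separable $C^*$-algebra. For $y\in\Sigma$, let $y_S=\bigotimes_{k\in S}y_k$, a unit vector in $V_S=\bigotimes_{k\in S}\bbR^{2^{k-1}+1}$. The lines $\bbR y_S$ form a real line bundle $L_S\subset\Xi\times V_S$. Each $v\in V_S$ defines a self-adjoint element $A_{S,v}\in\fT$ by
\[
A_{S,v}(y)=\ev{v,y_S}\gamma_S .
\]

These elements show that each evaluation $e_y:\fT\to\fD$ is surjective. Its kernel $J_x$ depends only on the orbit $x=[y]$. For $A\in\fT$, the function $\norm{A(y)}$ descends to a continuous function on $\Xi$, so $J_x$ is the closed ideal generated by $C_0(\Xi\setminus\{x\})$. An irreducible representation is scalar on the central subalgebra $C(\Xi)$, and therefore factors through one of the simple algebras $\fT/J_x\cong\fD$. The sets $\{x:A\notin J_x\}$ are open, and every open subset of $\Xi$ arises in this way from some $A\in C(\Xi)$. Thus $\Prim(\fT)=\Xi$, and all irreducible representations of $\fT$ are essential.

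The next lemma is the obstruction behind the Borsuk--Ulam theorems of \cite{Ramos,Guth}. We include the computation.

\begin{lem}\label{lem:SW}
Let $K$ be a compact Hausdorff space and let $f:K\to\Xi$ be a continuous map that is injective on singular cohomology with coefficients in $\bbF_2$. If $\sigma_S$ is a continuous section of $f^*L_S$ for each $S$, then the $\sigma_S$ have a common zero.
\end{lem}

\begin{proof}
Suppose not. By compactness there is an $m$ such that the $\sigma_S$ with $S\subset\{1,\ldots,m\}$ have no common zero. Then $f^*w=0$, where $w$ is the top Stiefel--Whitney class of the direct sum of the corresponding $L_S$. Let $u_k$ be the degree one generator coming from the $k$th factor of $\Xi$. Since $w_1(L_S)=\sum_{k\in S}u_k$, grouping the sets $S$ by their largest element gives
\[
w=p_1\cdots p_m,\qquad p_k=\prod_{R\subset\{1,\ldots,k-1\}}\Big(u_k+\sum_{j\in R}u_j\Big).
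\]
We have $p_k\equiv u_k^{2^{k-1}}$ modulo $u_1,\ldots,u_{k-1}$, and each of $u_1,\ldots,u_{k-1}$ annihilates $\prod_{j<k}u_j^{2^{j-1}}$. By induction, $w=\prod_{k\le m}u_k^{2^{k-1}}$. This is the nonzero top class of the product of the first $m$ factors, which is a retract of $\Xi$. So $w\ne0$, contradicting the injectivity of $f^*$.
\end{proof}

\begin{thm}\label{thm:twisted}
The map $\kappa:\sP(\fT)\to\Xi$ is a Serre fibration and a weak homotopy equivalence, and all its fibers are homeomorphic to $\ell^2$. However, it has no continuous section, and $\sP(\fT)$ is not homotopy equivalent to any compact Hausdorff space. In particular, $\sP(\fT)$ is homotopy equivalent neither to $\Xi$ nor to $\sP(C(\Xi,\fD))$.
\end{thm}

\begin{proof}
The first sentence follows from Corollaries \ref{cor:main} and \ref{cor:weak_equivalence}.

Define continuous maps $\sigma_S:\sP(\fT)\to V_S$ by $\ev{v,\sigma_S(\psi)}=\psi(A_{S,v})$. Every $\psi\in\sP(\fT)$ has the form $\omega\circ e_y$ with $\omega\in\sP(\fD)$, and then $\sigma_S(\psi)=\omega(\gamma_S)y_S$. Thus $\sigma_S$ is a section of $\kappa^*L_S$. At a common zero of these sections we would have $\omega=\tau$, which is impossible since $\tau$ is not pure.

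Now let $K$ be compact Hausdorff and let $g:K\to\sP(\fT)$ be continuous. The sections $\sigma_S\circ g$ have no common zero, so by Lemma \ref{lem:SW} the map $\kappa\circ g$ is not injective on cohomology. It is therefore not a weak homotopy equivalence. Hence $g$ is neither a section of $\kappa$ nor a homotopy equivalence. Finally, $\sP(C(\Xi,\fD))\cong\Xi\times\sP(\fD)$ is homotopy equivalent to $\Xi$ by Corollary \ref{cor:main}.
\end{proof}

A $C^*$-algebra $\fA$ has the \textit{Global Glimm Property} if, for every positive $A\in\fA$ and $\varepsilon>0$, there is an $R\in\overline{A\fA A}$ with $R^2=0$ such that $(A-\varepsilon)_+$ lies in the closed ideal generated by $R$. The \textit{Global Glimm Problem} asks whether every nowhere scattered $C^*$-algebra has this property; see \cite{TVglimm} for its history and \cite{Thiel} for a recent use of the property. Blanchard and Kirchberg \cite{BK} gave a positive answer when the primitive ideal space is Hausdorff and finite-dimensional. The algebra $\fT$ shows that finite-dimensionality is needed there. We are not aware of an earlier counterexample.

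\begin{cor}\label{cor:glimm}
The unital, separable, nowhere scattered $C^*$-algebra $\fT$ has no full square-zero element. Hence it does not have the Global Glimm Property.
\end{cor}

\begin{proof}
Let $R\in\fT$ satisfy $R^2=0$, and put $A=R+R^*$. Since $\tau$ is $\alpha$-invariant, $[y]\mapsto\tau(\gamma_SA(y))\,y_S$ is a well-defined continuous section of $L_S$. By Lemma \ref{lem:SW}, applied to the identity of $\Xi$, these sections have a common zero $[y]$. Faithfulness of $\tau$ then gives $A(y)=\lambda\1$ with $\lambda=\tau(A(y))$. Consequently
\[
R(y)R(y)^*R(y)=R(y)A(y)R(y)=\lambda R(y)^2=0 .
\]
So $R(y)=0$, and $R$ lies in the proper ideal $J_{[y]}$. The Global Glimm Property thus fails for the element $\1$.
\end{proof}

We close by showing that Corollaries \ref{cor:main} and \ref{cor:weak_equivalence} fail without separability, as does the theorem of \cite{SP}. A type II$_1$ factor is a nonelementary simple $C^*$-algebra of real rank zero, so it satisfies all the remaining hypotheses.

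\begin{prop}\label{prop:nonseparable}
If $\fA$ is a von Neumann algebra, then every weak*-continuous map from a metrizable space to $\sP(\fA)$ is norm-continuous. If $\fA$ is a type \textnormal{II}$_1$ factor, then $\pi_2(\sP(\fA),\omega)\cong\bbZ$ for every $\omega\in\sP(\fA)$.
\end{prop}

\begin{proof}
Let $\psi_n\to\omega$ be a weak*-convergent sequence in $\sP(\fA)$. By Pfitzner's theorem \cite{Pfitzner}, weak*-convergent sequences in the dual of a von Neumann algebra converge weakly. Hence $\psi_n(P)\to1$, where $P\in\fA^{**}$ is the support projection of $\omega$. Purity gives $PAP=\omega(A)P$ for all $A\in\fA$. By the Cauchy--Schwarz inequality,
\[
\norm{\psi_n-\omega}\le2\sqrt{1-\psi_n(P)}+1-\psi_n(P)\longrightarrow0 .
\]
This proves the first assertion, so the two topologies give the same homotopy groups. In the norm topology, the path component of $\omega$ is homeomorphic to $\bbP\cH_\omega$, where $\cH_\omega$ is its GNS Hilbert space; see \cite{SMQ}. For a type II$_1$ factor, $\cH_\omega$ is infinite-dimensional, so $\pi_2(\bbP\cH_\omega)\cong\bbZ$.
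\end{proof}

\begin{thebibliography}{BHM{\tiny$^+$}23}

\bibitem[AAP86]{AAP} C.~A. Akemann, J.~Anderson, and G.~K. Pedersen, \emph{Excising states of $C^*$-algebras}, Canad. J. Math. \textbf{38} (1986), 1239--1260.

\bibitem[And66]{Anderson} R.~D. Anderson, \emph{Hilbert space is homeomorphic to the countable infinite product of lines}, Bull. Amer. Math. Soc. \textbf{72} (1966), 515--519.

\bibitem[BHM$^+$23]{BHM} A.~Beaudry, M.~Hermele, J.~Moreno, M.~J. Pflaum, M.~Qi, and D.~D. Spiegel, \emph{Homotopical foundations of parametrized quantum spin systems}, arXiv:2303.07431.

\bibitem[BK04]{BK} E.~Blanchard and E.~Kirchberg, \emph{Global Glimm halving for $C^*$-bundles}, J. Operator Theory \textbf{52} (2004), 385--420.

\bibitem[BO08]{BO} N.~P. Brown and N.~Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.

\bibitem[Dix77]{Dixmier} J.~Dixmier, \emph{$C^*$-algebras}, North-Holland, 1977.

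\bibitem[Eil99]{Eilers} S.~Eilers, \emph{Connectivity and components for $C^*$-algebras}, Math. Scand. \textbf{84} (1999), 119--136.

\bibitem[Eng89]{Engelking} R.~Engelking, \emph{General topology}, 2nd ed., Heldermann, 1989.

\bibitem[Gli60]{Glimm} J.~Glimm, \emph{A Stone--Weierstrass theorem for $C^*$-algebras}, Ann. of Math. \textbf{72} (1960), 216--244.

\bibitem[Gut15]{Guth} L.~Guth, \emph{Polynomial partitioning for a set of varieties}, Math. Proc. Cambridge Philos. Soc. \textbf{159} (2015), 459--469.

\bibitem[HK24]{HK} H.~Harnisch and E.~Kirchberg, \emph{The inverse problem for primitive ideal spaces}, arXiv:2401.05917.

\bibitem[HRW07]{HRW} I.~Hirshberg, M.~R{\o}rdam, and W.~Winter, \emph{$C_0(X)$-algebras, stability and strongly self-absorbing $C^*$-algebras}, Math. Ann. \textbf{339} (2007), 695--732.

\bibitem[JS99]{JS} X.~Jiang and H.~Su, \emph{On a simple unital projectionless $C^*$-algebra}, Amer. J. Math. \textbf{121} (1999), 359--413.

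\bibitem[Kel31]{Keller} O.-H. Keller, \emph{Die Homoiomorphie der kompakten konvexen Mengen im Hilbertschen Raum}, Math. Ann. \textbf{105} (1931), 748--758.

\bibitem[Kro76]{Kroonenberg} N.~Kroonenberg, \emph{Pseudo-interiors of hyperspaces}, Compositio Math. \textbf{32} (1976), 113--131.

\bibitem[LOS78]{LOS} J.~Lindenstrauss, G.~Olsen, and Y.~Sternfeld, \emph{The Poulsen simplex}, Ann. Inst. Fourier \textbf{28} (1978), 91--114.

\bibitem[Mic56a]{MichaelI} E.~Michael, \emph{Continuous selections. I}, Ann. of Math. \textbf{63} (1956), 361--382.

\bibitem[Mic56b]{MichaelII} E.~Michael, \emph{Continuous selections. II}, Ann. of Math. \textbf{64} (1956), 562--580.

\bibitem[Ped79]{Pedersen} G.~K. Pedersen, \emph{$C^*$-algebras and their automorphism groups}, Academic Press, 1979.

\bibitem[Pfi94]{Pfitzner} H.~Pfitzner, \emph{Weak compactness in the dual of a $C^*$-algebra is determined commutatively}, Math. Ann. \textbf{298} (1994), 349--371.

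\bibitem[Ram96]{Ramos} E.~A. Ramos, \emph{Equipartition of mass distributions by hyperplanes}, Discrete Comput. Geom. \textbf{15} (1996), 147--167.

\bibitem[SMQ$^+$22]{SMQ} D.~Spiegel, J.~Moreno, M.~Qi, M.~Hermele, A.~Beaudry, and M.~J. Pflaum, \emph{Continuous dependence on the initial data in the Kadison transitivity theorem and GNS construction}, arXiv:2112.13315.

\bibitem[SP24]{SP} D.~D. Spiegel and M.~J. Pflaum, \emph{On the weak contractibility of the space of pure states}, arXiv:2402.03605.

\bibitem[Thi26]{Thiel} H.~Thiel, \emph{Ranks of operators and pureness of $C^*$-algebras}, arXiv:2610.06761.

\bibitem[TT61]{TT} J.~Tomiyama and M.~Takesaki, \emph{Applications of fibre bundles to the certain class of $C^*$-algebras}, T\^ohoku Math. J. \textbf{13} (1961), 498--522.

\bibitem[TV23]{TVglimm} H.~Thiel and E.~Vilalta, \emph{The Global Glimm Property}, Trans. Amer. Math. Soc. \textbf{376} (2023), 4713--4744.

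\bibitem[TV24]{TVnowhere} H.~Thiel and E.~Vilalta, \emph{Nowhere scattered $C^*$-algebras}, J. Noncommut. Geom. \textbf{18} (2024), 231--263.

\bibitem[TW07]{TW} A.~S. Toms and W.~Winter, \emph{Strongly self-absorbing $C^*$-algebras}, Trans. Amer. Math. Soc. \textbf{359} (2007), 3999--4029.

\end{thebibliography}

\end{document}
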